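# Nonlinear damping for the Vlasov–Poisson system in a bounded domain with diffusely reflecting walls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Maxwellian is nonlinearly asymptotically stable for a neutral collisionless plasma in a bounded domain of $\mathbb R^d$, $d\ge2$, with diffusely reflecting walls. The perturbation and the electric field are $O(t^{-d})$. The domain need not be convex, the Debye length is arbitrary, and the data need no regularity. For $d\ge3$ the perturbation may have large amplitude, provided it is small in $L^1$. The rate for the distribution function is optimal, and the result is false for $d=1$.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$ be bounded, open and connected, with $C^3$ boundary and outer normal $n$. Put $\gamma_\pm=\{(x,v)\in\partial\Omega\times\mathbb R^d:\pm v\cdot n(x)>0\}$ and
$$\mu(v)=(2\pi)^{-d/2}e^{-|v|^2/2},\qquad \rho_F=\int F\,dv,\qquad PF=c_0\int F\,(v\cdot n)_+\,dv .$$
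Here $c_0=\sqrt{2\pi}$, so that $P\mu=1$. We consider
$$\begin{gathered}
\partial_tF+v\cdot\nabla_xF+E\cdot\nabla_vF=0,\qquad E=-\nabla\phi,\qquad -\Delta\phi=\kappa(\rho_F-1),\\
F=\mu\,PF\ \text{ on }\gamma_-,\qquad F(0)=F_0 .
\end{gathered}\tag{1}$$
The constant $\kappa\ge0$ is arbitrary, and $\phi$ satisfies either the homogeneous Dirichlet or the homogeneous Neumann condition. The question is whether the steady state $F=\mu$, $E=0$ attracts nearby solutions of the same mass. The only dissipation is at the wall. Slow particles take arbitrarily long to reach it, and the self-consistent field could trap them for ever.

### Previous results

*Without a field* ($\kappa=0$), Kuo, Liu and Tsai [KLT] obtained the rate $t^{-d}$ in a ball. Bernou [Be] and Bernou and Fournier [BF] obtained it in $L^1$ in general domains, up to logarithms. Lods and Mokhtar-Kharroubi [LM] treated general diffuse kernels by a Tauberian method. Jin and Kim [JK] proved the rate $t^{-3}\log^2t$ in $L^\infty_xL^1_v$ in strictly convex domains of $\mathbb R^3$, and presented it as a step towards the Vlasov–Poisson problem.

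*With a field and a wall*, Mischler [M2] constructed global renormalized solutions. Ben Abdallah and Dolbeault [BD] studied long-time behaviour by relative entropy, with conditional conclusions in the collisionless case. The known decay theorems rely on a further mechanism: collisions [CKL, CJ], dominant gravity with prescribed inflow [K], or a flow into an absorbing wall [STZ].

*Without a wall*, nonlinear Landau damping holds on the torus for analytic or Gevrey data [MV, BMM], and it fails at low regularity [LZ]. For unscreened interactions in the whole space it is known near the Poisson equilibrium [IPWW, IN].

To my knowledge, asymptotic stability of $\mu$ for (1) was not known for any bounded domain and any $\kappa>0$, even without a rate.

### New results

Let $w(v)=(1+|v|)^{-d-2}$. A *solution* is a weak solution bounded by a multiple of $w$ on bounded time intervals; the precise definition is in §2.

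**Theorem 1.** *Let $d\ge2$. There are $\varepsilon_0,C>0$ and a positive function $\varepsilon_1(\cdot)$, depending only on $\Omega$ and $\kappa$, with the following property. Let*
$$F_0\ge0,\qquad \iint F_0\,dx\,dv=|\Omega|,\qquad |F_0-\mu|\le Aw,$$
*and assume either*

* *(a) $A\le\varepsilon_0$, or*
* *(b) $d\ge3$, $A$ is arbitrary, and $\|F_0-\mu\|_{L^1}\le\varepsilon_1(A)$.*

*Then (1) has a global nonnegative solution. Every solution with datum $F_0$ satisfies $|F-\mu|\le CAw$ and*
$$\|E(t)\|_{L^\infty(\Omega)}+\operatorname*{ess\,sup}_{x\in\Omega}\int|F(t,x,v)-\mu(v)|\,dv\le \frac{CA}{(1+t)^{d}} .$$

**Theorem 2.**

*(i) Let $\alpha>0$. In Theorem 1(a), suppose that $F_0-\mu\ge\alpha A$ for $|v|\le1$, and that $A$ is small in terms of $\alpha$. Then $\|F(t)-\mu\|_{L^1}\ge cAt^{-d}$ for all $t\ge t_0$ if $d\ge3$, and for $t_0\le t\le e^{c/A}$ if $d=2$. The constants $c,t_0>0$ do not depend on $A$.*

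*(ii) Let $d=1$, $\Omega=(-1,1)$ and $\kappa>0$. For every $A>0$, (1) has a positive stationary solution of mass $|\Omega|$ with $|F-\mu|\le Aw$ and $E\not\equiv0$.*

Even for $\kappa=0$, Theorem 1 removes the logarithm and the convexity assumption from the $L^\infty_xL^1_v$ bound of [JK]. I do not prove uniqueness of solutions; the estimate holds for all of them. The optimality statement concerns $F-\mu$, not $E$ alone.

### Method

The starting point is the idea of [LM]. The transport generator has spectrum on the whole imaginary axis. Nevertheless, the Laplace transform of the wall-to-wall operator extends to that axis and has a compact power. It has the eigenvalue $1$ only at frequency zero, where zero mass removes the obstruction. A Tauberian argument then leaves the slow particles to fix the rate.

We apply this idea to the pair (wall flux, charge density). Three further points are needed.

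1. The coupled operator has no resonance on the imaginary axis, for any $\kappa$ (§4).
2. The operator depends continuously, in operator norm, on the field that bends the trajectories (§5). Thus the term $E\cdot\nabla_vF$ costs no derivative.
3. A field of size $t^{-2}$ does not trap particles faster than $C/t$ (§3). This lets the argument close exactly when $d\ge2$.

## 2. Standard tools

Fix $p=2d$, so that $W^{1,p}(\Omega)\subset C^{1/2}(\overline\Omega)$. Unless stated otherwise, $C$ depends only on $\Omega$ and $\kappa$. In particular it does not depend on the finite time horizon $T$.

**The Poisson equation.** Let $Gr$ solve $-\Delta Gr=\kappa r$ with the chosen boundary condition. In the Neumann case, subtract the mean of $r$ and take $Gr$ with mean zero. Then
$$\|Gr\|_{W^{2,p}}\le C\|r\|_{L^p},\qquad \|\nabla Gr\|_{L^1}\le C\|r\|_{L^1},\qquad \int_\Omega r\,\overline{Gr}\ge0 .\tag{2}$$
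For the $L^1$ bound see [BS].

**Transport.** Let $E\in L^\infty(0,T;W^{1,p}(\Omega))$, and let $q/w$ and $g_0/w$ be bounded. Write $\mathcal D_E=\partial_t+v\cdot\nabla_x+E\cdot\nabla_v$. A *solution* of $\mathcal D_Eg=q$, $g(0)=g_0$, is a function $g$ together with a boundary trace, also written $g$. Both are bounded by a multiple of $w$, and
$$\int_0^T\!\!\iint(g\,\mathcal D_E\psi+q\psi)+\iint g_0\psi(0)=\int_0^T\!\!\iint_{\partial\Omega\times\mathbb R^d}g\psi\,v\cdot n$$
for all $\psi\in C_c^1([0,T)\times\overline\Omega\times\mathbb R^d)$.

By Mischler's trace theorem [M1], such a $g$ lies in $C([0,T];L^1)$. Moreover, for $\beta\in C^1$ with $\beta(0)=0$, the function $\beta(g)$ is a solution with source $\beta'(g)q$ and trace $\beta(g)$. Letting $\beta$ tend to the absolute value gives
$$\|g(t)\|_{L^1}+\int_0^t\!\!\iint_{\partial\Omega\times\mathbb R^d}|g|\,v\cdot n\le\|g_0\|_{L^1}+\int_0^t\|q\|_{L^1}.\tag{3}$$
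Without absolute values this holds with equality; we call that the mass identity. By (3), a solution is determined by $g_0$, $q$ and its trace on $\gamma_-$. For smooth $E$, the solution with given inflow exists, and both it and its outgoing trace are given by integration along characteristics [Ba, BP].

**The Paley–Wiener theorem** ([G]; [P, Theorem 0.7]). Let $\mathcal X$ be a Banach space and $K\in L^1(\mathbb R_+;\mathcal B(\mathcal X))$, with Laplace transform $\widehat K$. If $I-\widehat K(\lambda)$ is invertible whenever $\operatorname{Re}\lambda\ge0$, then there is $R\in L^1(\mathbb R_+;\mathcal B(\mathcal X))$ with $R=K+K*R=K+R*K$.

## 3. A renewal equation

Call $E$ *$\delta$-admissible* if $\|E(t)\|_{W^{1,p}(\Omega)}\le\delta(1+t)^{-2}$ on $(0,T)$. For such a field, consider the linear problem
$$\mathcal D_Eg=-\mu\,v\cdot\nabla G\rho_g,\qquad g=\mu Pg\ \text{ on }\gamma_-,\qquad g(0)=g_0,\tag{4}$$
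where $|g_0|\le Aw$ and $\iint g_0=0$. The function $F=\mu+g$ solves (1) exactly when $g$ solves (4) with $E=-\nabla G\rho_g$.

Let $\mathcal X=L^\infty(\partial\Omega)\times L^p(\Omega)$, with the maximum of the two norms denoted $|\cdot|$. Let
$$\mathcal Y=L^\infty((0,T)\times\partial\Omega)\times L^\infty(0,T;L^p(\Omega)),\qquad \|U\|=\operatorname*{ess\,sup}_{0<t<T}|U(t)| .$$
Given $U=(j,r)\in\mathcal Y$, put $e=-\nabla Gr$ and consider the inflow problem
$$\mathcal D_Eg=\mu\,v\cdot e,\qquad g=j\mu\ \text{ on }\gamma_-,\qquad g(0)=g_0 .\tag{5}$$
We write its solution as $g=S_Eg_0+\Lambda_EU$. We extend $U$ by zero to $t<0$, and use Borel representatives for which essential bounds hold everywhere.

A *smooth $\delta$-field* is a field $E\in C_c^\infty(\mathbb R\times\mathbb R^d)$ with
$$\|E(t)\|_{L^\infty}+\|\nabla E(t)\|_{L^p}\le\delta(1+|t|)^{-2},\qquad \delta\le1 .$$
By extension and mollification, every $\delta$-admissible field with $\delta$ small is an $L^1$ limit of smooth $C\delta$-fields.

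For a smooth field and a given point $(t,x,v)$, define the backward characteristic by
$$X'(s)=-V(s),\qquad V'(s)=-E(t-s,X(s)),\qquad (X,V)(0)=(x,v).$$
Then $|V(s)-v|\le2\delta$ and
$$X(s)=x-sv+\int_0^s(s-\sigma)E(t-\sigma,X(\sigma))\,d\sigma .\tag{6}$$
Let $\tau_E=\inf\{s>0:X(s)\notin\Omega\}$, and write $\tau(x,v)$ for this time when $E=0$. For $x\in\Omega$, and for $(x,v)\in\gamma_+$,
$$\begin{aligned}
S_Eg_0&=\mathbf 1_{\tau_E>t}\,g_0(X(t),V(t)),\\
\Lambda_EU&=\mathbf 1_{\tau_E\le t}\,j(t-\tau_E,X(\tau_E))\,\mu(V(\tau_E))\\
&\quad+\int_0^{\min(\tau_E,t)}e(t-s,X(s))\cdot V(s)\,\mu(V(s))\,ds .
\end{aligned}\tag{7}$$
We call the two parts of $\Lambda_EU$ the wall term and the field term.

**Lemma 3 (only slow particles survive).** *For a smooth $\delta$-field, $\min(\tau_E,t)\le C/|v|$.*

*Proof.* Take $s=\frac12\min(\tau_E,t)$ in (6). Then $X(s)\in\overline\Omega$ and $t-\sigma\ge t/2\ge s$. Hence
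$$s|v|\le\operatorname{diam}\Omega+s^2(1+t/2)^{-2}\le\operatorname{diam}\Omega+1 .\qquad\square$$

In particular,
$$|\Lambda_EU|\le C\|U\|\,\Gamma(v),\qquad \Gamma(v)=e^{-|v|^2/4}(1+|v|^{-1}),\tag{8}$$
and $\Gamma$ is integrable because $d\ge2$. Set
$$[g]=\big\|\rho_{|g|}\big\|_{L^\infty(\Omega)}+\big\|P|g|\big\|_{L^\infty(\partial\Omega)} .$$

**Lemma 4.** *Let $E$ be $\delta$-admissible with $\delta$ small. Then (5) has a unique solution. Let $N\ge1$ and $\omega(t)=(1+t/N)^d$. For a.e. $t$,*
$$|S_Eg_0|\le CAw,\qquad [S_Eg_0(t)]\le CA(1+t)^{-d},\tag{9}$$
$$|\Lambda_EU|\le Cw\Big(\|U\|+\int_0^T|U(s)|\,ds\Big),\qquad [\Lambda_EU(t)]\le C\|U\|,\tag{10}$$
$$\big[\omega(t)\Lambda_EU(t)-\Lambda_E(\omega U)(t)\big]\le CN^{-1/2}\|\omega U\| .\tag{11}$$
*The pointwise bounds also hold for the traces.*

*Proof.* First let $E$ be smooth. By Lemma 3, $S_Eg_0$ vanishes unless $|v|\le C/t$, which gives (9). The bounds (10) follow from (7) and (8).

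For (11), put $\vartheta(s)=\omega(t)/\omega(t-s)-1$ for $0\le s\le t$. The function to be estimated is bounded by
$$C\|\omega U\|\,e^{-|v|^2/4}\Big(\mathbf 1_{\tau_E\le t}\,\vartheta(\tau_E)+\int_0^{\min(\tau_E,t)}\vartheta(s)\,ds\Big).$$
We integrate this against $(1+|v|)\,dv$, splitting $\vartheta$ at $s=t/2$.

For $s\le t/2$ we have $\vartheta(s)\le C\min(1,s/N)\le C(s/N)^{1/2}$. By Lemma 3, this part of the bracket is at most $CN^{-1/2}(|v|^{-1/2}+|v|^{-3/2})$. That function is locally integrable since $d\ge2$.

Values $s>t/2$ occur only when $|v|\le C/t$. For them, use $\vartheta(s)\le(\omega(t)-1)/\omega(t-s)$ and $\int_0^t\omega^{-1}\le\min(t,N)$. After integration in $v$, this part contributes at most $\|\omega U\|$ times
$$C(1+t)^{-d}\,(\omega(t)-1)\,(1+\min(t,N)).$$
For $t\le N$ this is at most $C(1+t)^{2-d}/N$. For $t\ge N$ it is at most $CN^{1-d}$. This proves (11).

For general $E$, take smooth fields $E_k\to E$. The corresponding solutions and traces are bounded by a fixed multiple of $w$. Every weak-* limit point solves (5), and (5) has at most one solution by (3). So the solutions and their traces converge weakly-*, and all the bounds pass to the limit. $\square$

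Define
$$\mathcal Og=\Big(Pg-\iint g\,dx\,dv,\ \ \rho_g\Big),\qquad \mathcal K_E=\mathcal O\Lambda_E .$$
Since $|\mathcal Og|\le C[g]$, the operator $\mathcal K_E$ is bounded on $\mathcal Y$. The mass term in $\mathcal O$ vanishes on solutions of (4). Its purpose is to remove the eigenvalue at frequency zero.

**Lemma 5.** *The solutions of (4) are exactly the functions $g=S_Eg_0+\Lambda_EU$ with $U\in\mathcal Y$ and*
$$(I-\mathcal K_E)U=\mathcal OS_Eg_0 .\tag{12}$$

*Proof.* Let $g$ solve (5), and put $m=\iint g$. Since $\int v\mu\,dv=0$, the mass identity gives
$$m'=-c_0^{-1}\int_{\partial\Omega}(Pg-j),\qquad m(0)=0 .$$
A solution of (4) solves (5) with $U=(Pg,\rho_g)$. Then $m=0$, so $U=\mathcal Og$, which is (12).

Conversely, (12) says that $j=Pg-m$ and $r=\rho_g$. Then $m'=-c_0^{-1}|\partial\Omega|\,m$. So $m=0$, and $g$ solves (4). $\square$

## 4. The Tauberian step

**Proposition 6.** *The operator $I-\mathcal K_0$ is invertible on $\mathcal Y$, and the norm of its inverse is bounded independently of $T$.*

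Let $\mathcal T$ be the set of $(x,v)\in(\Omega\times\mathbb R^d)\cup\gamma_+$ such that $v\ne0$ and $v\cdot n(x-\tau(x,v)v)<0$. These are the backward rays that meet the wall transversally. Put
$$a(x,v)=1\quad(x\in\Omega),\qquad a(x,v)=c_0(v\cdot n(x))_+\quad(x\in\partial\Omega).$$
For every $x\in\overline\Omega$,
$$(x,v)\in\mathcal T\quad\text{for a.e. } v\text{ with }a(x,v)>0 .\tag{13}$$
Indeed, the exceptional directions are critical values of the map $y\mapsto(x-y)/|x-y|$ on $\partial\Omega\setminus\{x\}$. So Sard's theorem applies, as in [LM, §6.1].

### Step 1. The kernel

Let $\chi(x,y)=1$ if the open segment from $x$ to $y$ lies in $\Omega$, and $\chi(x,y)=0$ otherwise. Substitute $v=(x-y)/s$ in (7) with $E=0$. In the wall term, $y\in\partial\Omega$ and $dv=s^{-d-1}|(x-y)\cdot n(y)|\,dS_y\,ds$. In the field term, $y\in\Omega$ and $dv=s^{-d}dy$. This gives
$$\int a\,\Lambda_0U\,dv=\int_0^tk(s)U(t-s)\,ds,$$
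where
$$k(s)(j,r)(x)=\int_{\partial\Omega}k_1\,j(y)\,dS_y-\int_\Omega k_2\cdot\nabla Gr(y)\,dy,$$
$$k_1=\frac{\chi\,|(x-y)\cdot n(y)|}{s^{d+1}}\,(a\mu)\Big(x,\frac{x-y}s\Big),\qquad k_2=\frac{\chi\,(x-y)}{s^{d+1}}\,(a\mu)\Big(x,\frac{x-y}s\Big).$$
Thus $\mathcal K_0U=K*U$, with
$$K(s)U=\Big(k(s)U|_{\partial\Omega}-\int_\Omega k(s)U,\ \ k(s)U|_\Omega\Big).$$

For $s\ge1$, both kernels are $O(s^{-d-1})$. For $s\le1$ we have the following bounds.

* For every $x$, $\int|k_2|\,dy\le\int|v|\,a\mu\,dv\le C$.
* For $x\in\partial\Omega$, we have $|(x-y)\cdot n(y)|\le C|x-y|^2$. So $k_1\le Cs^{1-d}e^{-|x-y|^2/4s^2}$, and $\int k_1\,dS_y\le C$.
* For $x\in\Omega$, we have $k_1\le Cs^{-d}e^{-|x-y|^2/4s^2}$. So $\int k_1\,dS_y\le Cs^{-1}e^{-\operatorname{dist}(x,\partial\Omega)^2/8s^2}$, and the $L^p(\Omega)$ norm of this is at most $Cs^{-1+1/p}$.

Let $\mathcal X_p=L^p(\partial\Omega)\times L^p(\Omega)$. For each $s>0$ the kernels are bounded, and they are continuous in $s$ uniformly in $(x,y)$. So $s\mapsto K(s)$ is norm continuous with values in $\mathcal B(\mathcal X_p,\mathcal X)$. Together with the bounds above, this gives $K\in L^1(\mathbb R_+;\mathcal B(\mathcal X))$.

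Bounded kernels on finite measure spaces define compact operators on $L^p$. Hence $K(s):\mathcal X\to\mathcal X_p$ is compact, and so $K(s')K(s)$ is compact on $\mathcal X$. Therefore $\widehat K(\lambda)^2$ is compact for $\operatorname{Re}\lambda\ge0$. By the Fredholm alternative, $I-\widehat K(\lambda)$ is invertible as soon as it is injective.

### Step 2. No resonance in the closed right half-plane

Let $\operatorname{Re}\lambda\ge0$ and $(j,r)=\widehat K(\lambda)(j,r)$. Put $\phi=Gr\in C^1(\overline\Omega)$ and
$$h(x,v)=e^{-\lambda\tau}j(x-\tau v)-\int_0^\tau e^{-\lambda s}\,v\cdot\nabla\phi(x-sv)\,ds,\qquad\tau=\tau(x,v).\tag{14}$$
This function is bounded, because $\tau|v|\le\operatorname{diam}\Omega$. Undoing the substitution of Step 1 gives $(j,r)=\mathcal O(\mu h)$. That is,
$$r=\int\mu h\,dv,\qquad j=P(\mu h)-m,\qquad m=\int_\Omega r .$$
Put $u=h+\phi$. Along each chord of $\Omega$ we have $\lambda h+v\cdot\nabla_xu=0$, and $h=j$ on $\gamma_-$. We use Green's formula obtained by integrating along chords [LM, §2.2].

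Applied to $\mu h$, it gives $(\lambda+c_0^{-1}|\partial\Omega|)\,m=0$, so $m=0$. Consequently the incoming value $b=j+\phi$ of $u$ equals $P(\mu u)$.

Applied to $\mu|u|^2$, it then gives a Darrozès–Guiraud type identity:
$$2\operatorname{Re}\lambda\,\Big(\iint\mu|h|^2+\int_\Omega r\bar\phi\Big)+\int_{\gamma_+}\mu\,|u-b|^2\,v\cdot n=0 .\tag{15}$$
By (2), every term is nonnegative. Hence
$$h(x,v)=j(x)\quad\text{a.e. on }\gamma_+ .\tag{16}$$

*Case $\operatorname{Re}\lambda>0$.* By (15), $h=0$. So $r=0$ and $\phi=0$, and (14) gives $j=0$.

*Case $\lambda=i\eta$ with $\eta\ne0$.* Write $v=|v|\sigma$, $\ell=\tau(x,\sigma)$ and $\xi=\eta/|v|$. By (14) and (16), for a.e. $x\in\partial\Omega$ and a.e. outgoing direction $\sigma$,
$$j(x)-e^{-i\xi\ell}j(x-\ell\sigma)+\int_0^\ell e^{-i\xi z}\,\sigma\cdot\nabla\phi(x-z\sigma)\,dz=0$$
for a.e. $\xi$ in a half-line. The left side is the Fourier transform of the compactly supported measure
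$$j(x)\,\delta_0-j(x-\ell\sigma)\,\delta_\ell+\mathbf 1_{(0,\ell)}(z)\,\sigma\cdot\nabla\phi(x-z\sigma)\,dz .$$
The transform is entire, so the measure is zero. Its atoms and its density vanish separately. Hence $j=0$, and $\phi$ is constant along almost every chord. By (14), $h=0$, and so $r=0$.

*Case $\lambda=0$.* Now $u$ is constant along chords. Call $x,y\in\partial\Omega$ *linked* if they are joined by a chord in $\Omega$ that is transversal at both ends. Linked pairs form an open set, and by (13) every boundary point belongs to such a pair. By (16), $b(x)=b(y)$ for a.e. linked pair. So, after a change on a null set, $b$ is locally constant and takes equal values at all linked points.

Suppose $b$ is not constant. Then a level set of $b$ and its complement split $\partial\Omega$ into two disjoint nonempty compact sets. Take a shortest path in $\overline\Omega$ between them. It meets $\partial\Omega$ only at its ends, so it is a chord. By minimality it is perpendicular to the wall at both ends. Its ends are therefore linked, which is a contradiction.

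Thus $u\equiv b$ is constant and $r+Gr=b$. Multiply by $\bar r$ and integrate. Since $\int r=0$, (2) gives $r=0$. Then $b=0$ and $j=0$.

### Step 3. Inversion

The Paley–Wiener theorem now provides a resolvent kernel $R\in L^1$. So $I+R*$ is the inverse of $I-\mathcal K_0$ on $C([0,T];\mathcal X)$.

Every $U\in\mathcal Y$ is strongly measurable with values in $\mathcal X_p$. Hence $K*U$ is a Bochner integral in $\mathcal X$. It is continuous in $t$, by continuity of translations in $L^1$. So $\mathcal K_0$ maps $\mathcal Y$ into $C([0,T];\mathcal X)$.

It follows that, for $Z\in\mathcal Y$, the equation $(I-\mathcal K_0)U=Z$ has the unique solution
$$U=Z+\mathcal K_0Z+R*\mathcal K_0Z .$$
This proves Proposition 6. $\square$

## 5. Continuity with respect to the field

**Proposition 7.** *For every $\theta>0$ there is $\delta>0$, independent of $T$, such that $\|\mathcal K_E-\mathcal K_0\|_{\mathcal B(\mathcal Y)}\le\theta$ for every $\delta$-admissible $E$.*

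Since $j$ is merely bounded, it is not enough to know that trajectories are close. We must compare the distributions of the exit time and exit point in total variation, and we have no uniform Lipschitz bound on $E$.

By the weak-* convergence in the proof of Lemma 4, it suffices to treat smooth $\delta$-fields. Fix $(t,x)$ and write the characteristic as $X(s,v)$. Define its mean velocity
$$W(s,v)=\frac{x-X(s,v)}s=v-\int_0^s\Big(1-\frac\sigma s\Big)E(t-\sigma,X(\sigma,v))\,d\sigma .\tag{17}$$
Then $|W-v|\le2\delta$ and $|\partial_sW|\le\delta$.

### Step 1. A Lipschitz estimate off a small set

*Fix $L,R_0>0$. For small $\delta$ there is a Borel set $H\subset\{|v|\le R_0\}$ with $|\{|v|\le R_0\}\setminus H|\le C\sqrt\delta$ such that*
$$|W(s,v)-W(s,v')-(v-v')|\le4L\sqrt\delta\,|v-v'|\qquad(v,v'\in H,\ 0<s\le L).\tag{18}$$
*Here $C$ depends on $L$ and $R_0$, but not on $t$, $x$ or $E$.*

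We use maximal functions along trajectories, following Crippa and De Lellis [CD]. Let $M(t,\cdot)$ be a suitable dimensional multiple of the Hardy–Littlewood maximal function of $|\nabla E(t,\cdot)|$. Then
$$|E(t,y)-E(t,y')|\le\big(M(t,y)+M(t,y')\big)|y-y'|,\qquad\|M(t)\|_{L^p}\le C\delta .$$
For $s\le L$, let
$$H_s=\Big\{|v|\le R_0:\ \int_0^sM(t-\sigma,X(\sigma,v))\,d\sigma\le\sqrt\delta\Big\},\qquad H=H_L .$$
Take $v,v'\in H_s$, and put $\Delta=\sup_{\sigma\le s}|W(\sigma,v)-W(\sigma,v')|$. Then $|X(\sigma,v)-X(\sigma,v')|\le L\Delta$ for $\sigma\le s$. So (17) gives
$$|W(\sigma,v)-W(\sigma,v')-(v-v')|\le2L\sqrt\delta\,\Delta\qquad(\sigma\le s).$$
Assume $8L\sqrt\delta\le1$. Then $\Delta\le2|v-v'|$, and the inequality in (18) holds on $H_s$ up to time $s$.

In particular, $|X(s,v)-X(s,v')|\ge\frac s2|v-v'|$ on $H_s$. So the image under $X(s,\cdot)$ of Lebesgue measure on $H_s$ has density at most $(2/s)^d$. By Hölder's inequality,
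$$\int_{H_s}M(t-s,X(s,v))\,dv\le C\delta\,s^{-d/p}=C\delta\,s^{-1/2}.$$
If $|v|\le R_0$ and $v\notin H$, then $\int_0^L\mathbf 1_{H_s}(v)\,M(t-s,X(s,v))\,ds=\sqrt\delta$. Integrating in $v$ gives $\sqrt\delta\,|\{|v|\le R_0\}\setminus H|\le C\delta$, as claimed.

### Step 2. Straightening the trajectories

Let $(x_0,v_0)\in\mathcal T$ and $\tau_0=\tau(x_0,v_0)$. Let $\zeta$ be a $C^2$ defining function of $\Omega$, negative inside. The function $s\mapsto\zeta(x_0-sv_0)$ is negative on $(0,\tau_0)$ and has positive derivative at $\tau_0$. At $s=0$ it is either negative, or zero with negative derivative.

Hence there is $c>0$ with the following property. Any curve that starts in $\overline\Omega$ and is sufficiently $C^1$-close to this ray on $[0,\tau_0+c]$ meets $\partial\Omega$ at exactly one time in $(0,\tau_0+c]$. That time is its first exit time, and the crossing is transversal. The time is a Lipschitz function of the curve in the uniform norm.

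It follows that $\mathcal T$ is relatively open in $\overline\Omega\times\mathbb R^d$, and that $\tau$ is Lipschitz on compact subsets of $\mathcal T$.

Now let $(x,v)$ range over a compact set $\mathcal N\times B\subset\mathcal T$, and let $\delta$ be small. The constants in the rest of this step, and in the $O(\cdot)$ terms of Step 3, may depend on this set. We have $|\tau_E(v)-\tau(x,v)|\le C\delta$. Define
$$\Phi(v)=W(\tau_E(v),v),\qquad\text{so that}\quad|\Phi(v)-v|\le2\delta .$$
The ray $s\mapsto x-s\Phi(v)$ reaches the wall point $X(\tau_E(v),v)$ at time $\tau_E(v)$. By uniqueness of the crossing,
$$\tau_E(v)=\tau(x,\Phi(v)),\qquad X(\tau_E(v),v)=x-\tau(x,\Phi(v))\,\Phi(v).\tag{19}$$

Apply Step 1 with $L$ larger than all these exit times and with $B\subset\{|v|\le R_0\}$. For $v,v'\in B\cap H$, (18) and (19) give
$$\begin{aligned}
|\Phi(v)-\Phi(v')-(v-v')|&\le C\sqrt\delta\,|v-v'|+\delta\,|\tau_E(v)-\tau_E(v')|\\
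&\le C\sqrt\delta\,|v-v'|+C\delta\,|\Phi(v)-\Phi(v')| .
\end{aligned}$$
So $\Phi$ is bi-Lipschitz on $B\cap H$, with both constants $1+O(\sqrt\delta)$. The image of Lebesgue measure on $B\cap H$ therefore has density $1+O(\sqrt\delta)$ on $B'=\Phi(B\cap H)$.

Put $\nu(v)=a(x,v)\mu(v)$, which is Lipschitz in $v$. Since $|B\setminus H|=O(\sqrt\delta)$, every Borel function $J$ with $|J|\le1$ satisfies
$$\int_B\nu(v)\,J(\Phi(v))\,dv=\int_{B'}\nu J\,dv+O(\sqrt\delta).\tag{20}$$

### Step 3. Conclusion

Let $\|U\|\le1$ and $Q_E(t,x)=\int a\,\Lambda_EU\,dv$. Fix $x_0\in\overline\Omega$ and $\theta'>0$. By (13) and the openness of $\mathcal T$, we can choose a compact set $B$ and a compact neighbourhood $\mathcal N$ of $x_0$ such that
$$\mathcal N\times B\subset\mathcal T,\qquad\int_{\mathbb R^d\setminus B}a(x,v)\Gamma(v)\,dv\le\theta'\quad(x\in\mathcal N).$$
Here $\mathcal N$ is a neighbourhood in $\partial\Omega$ if $x_0\in\partial\Omega$, and in $\Omega$ otherwise.

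By (8), velocities outside $B$ contribute at most $C\theta'$ to $Q_E$ and to $Q_0$. This $C$ does not depend on $B$.

For $v\in B$, the field terms of $\Lambda_EU$ and $\Lambda_0U$ differ by $O(\sqrt\delta)$. Indeed, $e(t,\cdot)$ is bounded in $C^{1/2}$, while positions, velocities and exit times differ by $O(\delta)$.

For the wall terms, put $J(v)=j(t-\tau(x,v),\,x-\tau(x,v)v)$. By (19), the wall term of $Q_E$ over $B$ is the left side of (20), up to $O(\delta)$. The full wall term of $Q_0$ is $\int\nu J\,dv$. Applying (20) to the constant function $1$ shows that
$$\int_{\mathbb R^d\setminus B'}\nu\,dv=\int_{\mathbb R^d\setminus B}\nu\,dv+O(\sqrt\delta)\le C\theta'+O(\sqrt\delta).$$

Altogether, $|Q_E-Q_0|\le C\theta'+O(\sqrt\delta)$ on $\mathcal N$, uniformly in $t$, $T$, $U$ and $E$. By compactness, $Q_E-Q_0\to0$ as $\delta\to0$, uniformly on $\partial\Omega$ and on compact subsets of $\Omega$. The difference is bounded by (8), so it also tends to zero in $L^p(\Omega)$, with the same uniformity. Since
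$$\mathcal K_EU=\Big(Q_E|_{\partial\Omega}-\int_\Omega Q_E,\ \ Q_E|_\Omega\Big),$$
Proposition 7 follows. $\square$

## 6. Proof of Theorem 1

**Proposition 8.** *There are $\delta_*,C_*>0$, independent of $T$, such that for every $\delta_*$-admissible $E$, problem (4) has a unique solution. The solution and its trace satisfy $|g|\le C_*Aw$, and*
$$\|g(t)\|_{L^\infty_xL^1_v}\le C_*A(1+t)^{-d},\qquad\|g(t)\|_{L^1}\le e^{C_*t}\|g_0\|_{L^1}.\tag{21}$$

*Proof.* By Propositions 6 and 7, if $\delta_*$ is small then $I-\mathcal K_E$ is invertible, with a bound independent of $E$ and $T$. Lemma 5 gives existence and uniqueness.

Let $U$ solve (12), and let $\omega=(1+t/N)^d$. Then
$$(I-\mathcal K_E)(\omega U)=\omega\,\mathcal OS_Eg_0+\big(\omega\,\mathcal K_EU-\mathcal K_E(\omega U)\big).$$
By (9) and (11),
$$\|\omega U\|\le CA+CN^{-1/2}\|\omega U\| .$$
The left side is finite because $T<\infty$. Fix $N$ so large that the last term can be absorbed. Then $|U(t)|\le CA(1+t)^{-d}$. Now (9)–(11) give the pointwise bound and the first estimate in (21). That estimate holds for every $t$, by continuity in $L^1$.

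In (3), the boundary integrand integrates in $v$ to $c_0^{-1}(P|g|-|Pg|)\ge0$. By (2), the source has $L^1$ norm at most $C\|g\|_{L^1}$. Gronwall's lemma gives the second estimate in (21). $\square$

By (2), we can choose $\delta_1>0$ such that $-\nabla Gr$ is $\delta_*$-admissible whenever
$$\|r(t)\|_{L^p}\le\delta_1(1+t)^{-2}.\tag{22}$$
Put $g_0=F_0-\mu$. For suitable $\varepsilon_0$ and $\varepsilon_1(A)$, the solution in Proposition 8 satisfies
$$\|\rho_g(t)\|_{L^p}\le\tfrac12\delta_1(1+t)^{-2}.\tag{23}$$
In case (a), this follows directly from (21). In case (b) we have $d>2$, so (21) gives (23) for $t\ge T_A$, with $T_A$ depending on $A$. For $t\le T_A$, interpolation gives
$$\|\rho_g(t)\|_{L^p}\le(C_*A)^{1-1/p}\big(e^{C_*T_A}\varepsilon_1\big)^{1/p},$$
and (23) follows once $\varepsilon_1(A)$ is small.

**Every solution decays.** Let $F=\mu+g$ solve (1) on $[0,T]$. Then $\rho_g$ is bounded and continuous in $L^1$, hence continuous in $L^p$. At $t=0$ it satisfies (23), by the argument above with $E=0$.

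Let $T'\in(0,T]$ be maximal such that $r=\rho_g$ satisfies (22) on $[0,T']$. On that interval $g$ solves (4) with a $\delta_*$-admissible field, so (23) holds there. By continuity, $T'=T$. Proposition 8 and (2) now give the estimates of Theorem 1.

**Existence.** Let $\mathcal C$ be the set of functions $r:[0,\infty)\to L^p(\Omega)$ that satisfy (22) and
$$\|r(t)-r(t')\|_{W^{-1,p}}\le C_1A\,|t-t'| .$$
This set is convex. By the Arzelà–Ascoli theorem it is compact in $C_0([0,\infty);W^{-1,p}(\Omega))$.

For $r\in\mathcal C$, let $g$ be the global solution of (4) with $E=-\nabla Gr$. It satisfies $\partial_t\rho_g=-\operatorname{div}\int vg\,dv$ and $|g|\le C_*Aw$. Together with (23), this shows that $r\mapsto\rho_g$ maps $\mathcal C$ into itself if $C_1$ is large.

This map is continuous. Indeed, suppose $r_k\to r$ in $\mathcal C$. Then $r_k(t)\rightharpoonup r(t)$ in $L^p$ for each $t$, so $E_k(t)\to E(t)$ uniformly on $\Omega$. Every weak-* limit point of the $g_k$ and their traces therefore solves (4) with the field $E$, and equals $g$ by uniqueness. Compactness of $\mathcal C$ then gives $\rho_{g_k}\to\rho_g$ in $\mathcal C$.

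Schauder's theorem yields a fixed point, and hence a global solution $F=\mu+g$ of (1). Finally, (3) applied to $F$ gives
$$\|F(t)\|_{L^1}\le\|F_0\|_{L^1}=|\Omega|=\iint F(t),$$
so $F\ge0$. $\square$

## 7. Proof of Theorem 2

**(i)** Write $g=F-\mu=S_Eg_0+\Lambda_EU$ with $U=(Pg,\rho_g)$. By Theorem 1, $\|e(t)\|_\infty\le CA(1+t)^{-d}$. The smooth approximations $E_k$ of $E$ can be chosen to satisfy the same bound.

Fix a ball $B(x_0,3\ell)\subset\Omega$, and take $|x-x_0|<\ell$ and $|v|\le\ell/t$. By (6), the characteristics of $E_k$ satisfy, for $s\le t$,
$$|X(s)-x+sv|\le CA\int_0^tz(1+z)^{-d}\,dz<\ell .$$
The last inequality holds for all $t$ if $d\ge3$ and $A$ is small. If $d=2$, it holds for $t\le e^{c/A}$. In both cases $\tau_{E_k}>t$.

Also $|V(s)|\le\ell/t+CA\le1$ for large $t$ and small $A$. So (7) gives
$$S_{E_k}g_0+\Lambda_{E_k}U\ge\alpha A-CA\,(\ell/t+CA)\ge\alpha A/2$$
for $t\ge t_0$ and $A$ small. This bound passes to the weak-* limit $g$. It holds on a set of $(x,v)$ of measure comparable to $t^{-d}$, which proves (i).

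**(ii)** We construct a small Bernstein–Greene–Kruskal state [BGK]. Write $u=-\phi\ge0$ and $\mathcal E=v^2/2-u(x)$. For small $\epsilon>0$ and a constant $b$, set
$$F=\mu(v)e^{u(x)}+\epsilon(1+b\mathcal E)\mathbf 1_{\mathcal E<0}.$$
This is a function of $\mathcal E$ alone, so it is a weak solution of the stationary Vlasov equation whenever $u\in C^2$. Integrating in $v$ turns the Poisson equation into $u''=\kappa\Psi'(u)$, where
$$\Psi(u)=e^u-1-u+c_1\epsilon\,u^{3/2}\big(1-\tfrac25bu\big),\qquad c_1=\tfrac{4\sqrt2}3 .$$

Let $u_0=\epsilon^3$, and choose $b$ so that $\Psi(u_0)=0$. Then $bu_0=\frac52+O(\sqrt\epsilon)$. For small $\epsilon$, the function $u^{-3/2}\Psi(u)$ is concave on $(0,u_0]$ and tends to $c_1\epsilon$ at $0$. Hence
$$\Psi(u)\ge c_1\epsilon\,u^{3/2}(1-u/u_0)\qquad(0\le u\le u_0).$$
The even solution with $u(0)=u_0$ satisfies $u'^2=2\kappa\Psi(u)$. It decreases to $0$, which it reaches at
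$$|x|=\int_0^{u_0}(2\kappa\Psi)^{-1/2}\,du\le C\epsilon^{-1/2}u_0^{1/4}=C\epsilon^{1/4}<1 .$$
Since $\Psi(0)=\Psi'(0)=0$, its extension by zero is a $C^2$ solution on $(-1,1)$.

Near the walls $F=\mu$ and $\phi=0$, so all boundary conditions hold. The mass equals $|\Omega|$ because $\int u''=0$. Finally, $F>0$, $|F-\mu|\le C\epsilon w$, and $E=u'\not\equiv0$. $\square$
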